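\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\def\H{\mathbb{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Recognizing quasimock theta functions]
{Deciding whether a $q$-hypergeometric series is a quasimock theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}
\begin{abstract}
We give an algorithm which decides whether a $q$-hypergeometric series, with any number of summations, is a quasimock theta function. The weight, the level and the shadow are not part of the input. The algorithm also recognizes modular forms, quasimodular forms, mock theta functions and mixed quasimock theta functions. For series of bounded length, we bound the weight, the level and the order of vanishing by a polynomial in the height of the defining data. The proofs rest on an approximate linear relation between modular translates of the series.
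\end{abstract}

\maketitle

\section{Introduction}
The generalized rank moments of Bringmann, Lovejoy and Osburn \cite{BLO} have the generating functions
\begin{equation}\label{moments}
\mathcal{N}_{2v}(d,e;q)
:= \frac{(-dq,-eq;q)_{\infty}}{(q,deq;q)_{\infty}}\sum_{n \neq 0}
\frac{(-1)^{n-1}q^{n(n+1)/2+vn}(de)^n(-1/d,-1/e;q)_n}{(1-q^n)^{2v}(-dq,-eq;q)_n},
\end{equation}
where $(a;q)_n:=\prod_{0\le k<n}(1-aq^k)$ and $(a,b;q)_n:=(a;q)_n(b;q)_n$. At $d=e=0$ they count Andrews' marked Durfee symbols \cite{An1} and give quasimock theta functions \cite{BGM}. Three more quasimock specializations, and one quasimodular specialization, were found in \cite{BLO}. Each result depends on an identity linking the series to functions whose modularity was already known.

One of the questions behind \cite{BLO} is how to find other $q$-series with this property. It is part of the wider problem, emphasized by Zagier \cite{Za1}, of telling which $q$-hypergeometric series are modular. Asymptotics at roots of unity give necessary conditions. For Nahm sums these have led to the classification in rank one \cite{Za1}, to a condition in the Bloch group \cite{CGZ}, and recently to a classification in rank two \cite{HB}. A candidate which passes the tests still needs a proof, and this can be difficult, as the Kanade--Russell identities show (see \cite{Xi}). Bailey pairs produce many mock and mixed mock examples \cite{LO}, but they do not test a given series. The algorithms of Wilf and Zeilberger \cite{WZ} need both a conjectured identity and a free parameter; see \cite{Ba,Si} for work on identities without one.

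We show that the question can be settled for every given series by a finite computation.

\begin{theorem}\label{main1}
There is an algorithm which takes a $q$-hypergeometric series $f$ and decides whether $q^{\alpha}f(q)$ is a quasimock theta function for some $\alpha\in\Q$. The same is true for modular forms, quasimodular forms, mock theta functions and mixed quasimock theta functions. When the answer is yes, the algorithm returns $\alpha$ and a formula for $q^\alpha f(q)$ in terms of $\eta$, Eisenstein series, and Appell--Lerch sums and their derivatives.
\end{theorem}

Two bounds underlie the algorithm. In both, $f$ is a $q$-hypergeometric series of length at most $m$ and height at most $H$, and $C(m)$ is a computable constant.

\begin{theorem}\label{main2}
If $q^\alpha f(q)$ is a mixed quasimock theta function, then it is a sum of such functions, each of level at most $H^{C(m)}$ and of a single weight $k$ with $|k|\le H^{C(m)}$.
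\end{theorem}

\begin{theorem}\label{main3}
If $f\neq0$, then $f$ vanishes at $q=0$ to order at most $H^{C(m)}$.
\end{theorem}

Theorem \ref{main3} is an analogue of Sturm's bound \cite{St} (see \cite{Cr} for quasimodular forms), but it assumes no modularity. A bound of this shape is the best possible: the sum of $q^{n_m}$ over $n_1\ge H$, $n_2\ge Hn_1,\dots,n_m\ge Hn_{m-1}$ has order $H^m$.

We now define the terms used above. Write $\e(x):=e^{2\pi ix}$, $q^a:=\e(a\tau)$ for $\tau\in\H$, and $\delta_q:=q\frac{d}{dq}$. A \emph{$q$-hypergeometric series} is a finite sum of series
\begin{equation}\label{sum}
\sum_{n\in\Z^p\cap\mathcal P}P(n)\,\e(\ell(n))\,q^{Q(n)}\prod_{j=1}^s\left(\e(\beta_j)q^{a_j};q^{b_j}\right)_{L_j(n)}^{\varepsilon_j}.
\end{equation}
Here $\mathcal P$ is defined by finitely many rational linear inequalities, and $P,\ell,Q$ are rational polynomials with $\deg\ell\le1$ and $\deg Q\le2$. The numbers $\beta_j$, $a_j>0$, $b_j>0$ are rational, and $\varepsilon_j=\pm1$. Each $L_j$ is either $\infty$ or an integral polynomial of degree at most $1$ which is non-negative on $\Z^p\cap\mathcal P$. We require only that $Q(n)\to\infty$ on $\Z^p\cap\mathcal P$, so $Q$ may be indefinite or linear. The \emph{length} is at most $m$ if $p$, $s$, $\deg P$, the number of inequalities and the number of sums are at most $m$. The \emph{height} is at most $H$, where $H\ge2$, if all numerators and denominators in the data are at most $H$ in absolute value. These series form a ring containing all cyclotomic numbers. They include Nahm sums, Hecke-type sums, and the specializations of \eqref{moments} in which each of $d,e$ is zero or a root of unity times a rational power of $q$.

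A \emph{modular form} will mean a weakly holomorphic form of weight in $\frac12\Z$ on a congruence subgroup. The \emph{quasimodular forms} are the elements of the ring generated by these and $E_2$. For $\nu\in\{0,1\}$, a \emph{unary theta series} of weight $\nu+\frac12$ is a linear combination of the functions $\Theta^{(\nu)}_a(t\tau)$ with $a\in\Q$ and $t\in\Q_{>0}$, where
$$
\Theta_a^{(\nu)}(\tau):=\sum_{n\in a+\Z}n^\nu q^{n^2/2}.
$$
For $\kappa\in\{\frac12,\frac32\}$, a unary theta series $g$ of weight $2-\kappa$, and $\im\sigma\le0$, put
\begin{equation}\label{Rg}
R_g(\tau,\sigma):=\int_{-\sigma}^{i\infty}\frac{g(w)}{(-i(w+\tau))^{\kappa}}\,dw .
\end{equation}
A holomorphic function $\mu$ on $\H$ is a \emph{mock theta function} of weight $\kappa$ and \emph{shadow} $g$ if $\mu(\tau)+R_g(\tau,\overline\tau)$ transforms with weight $\kappa$ on a congruence subgroup and has at most linear exponential growth at the cusps. Up to normalization, this is the definition of Zagier \cite{Za2}, following Zwegers \cite{Zw}. (Other shadows are allowed in \cite{BLO}, but all the examples there are of this kind.) A \emph{mixed quasimock theta function} is a finite sum
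\begin{equation}\label{mixed}
h_0+\sum_{j\ge1}h_j\,\delta_q^{n_j}\mu_j
\end{equation}
with quasimodular forms $h_j$ and mock theta functions $\mu_j$. It is a \emph{quasimock theta function} if $h_1,h_2,\dots$ can be taken constant. Weights and levels of these functions are defined in Section 5.

Our main tool is a relation between the values of $f$ at the points $-1/(\tau+M)$, $-1/(\tau+2M),\dots$, for a suitable integer $M$. The relation has a bounded number of terms, its coefficients are polynomials of small degree, and it holds to high accuracy up to the real axis. Near a typical real point the coefficients are almost constant. On the same scale, a series vanishing to high order, or a mock modular form of high level, varies too much to satisfy such a relation. The guiding idea comes from the holomorphic quantum modular forms of Garoufalidis--Zagier and Garoufalidis--Wheeler \cite{GW,GZ}. We use smooth cutoffs in place of their state integrals, and so need no hypothesis on $Q$.

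In Section 2 we write $f$ in terms of constant terms of infinite products and estimate its growth. The relation is proved in Section 3, and Theorem \ref{main3} is deduced in Section 4. Section 5 concerns completions of the functions \eqref{mixed}. Theorem \ref{main2} is proved in Section 6 and Theorem \ref{main1} in Section 7. Throughout, $\N=\{0,1,2,\dots\}$, and implied constants depend computably on $m$ alone unless we say otherwise.

\section{Constant terms and growth}
\subsection{Reduction to constant terms}
We use the constant term method (see \cite{An2}). By Euler's identities,
\begin{equation}\label{euler}
(y;x)_\infty^{\pm1}=\sum_{n\ge0}E_n^{\pm}(x)y^n,\qquad
E_n^{-}(x):=\frac1{(x;x)_n},\qquad E_n^{+}(x):=\frac{(-1)^nx^{n(n-1)/2}}{(x;x)_n}.
\end{equation}

\begin{lemma}\label{reduce}
Let $f$ have length at most $m$ and height at most $H$. One can compute positive integers $C_0,e_0,t,M\le H^{O(1)}$ and an identity
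\begin{equation}\label{normal}
C_0\,q^{e_0}f(q^t)=\sum_\nu C_\nu\, q^{e_\nu}\int_{[0,1]^d}\prod_{l=1}^{m'}\left(\e(v_l\cdot\xi+\beta_l)q^{a_l};q^{b_l}\right)_\infty^{\varepsilon_l}d\xi
\end{equation}
with $H^{O(1)}$ terms and $d,m'=O(1)$. Each $C_\nu$ is an integer times a root of unity, and $e_\nu\in\N$. The data $v_l\in\Z^d$, $\beta_l\in[0,1)$, $a_l,b_l\in\Z_{>0}$ and $\varepsilon_l=\pm1$ depend on $\nu$. All these quantities have size at most $H^{O(1)}$, and all $M/b_l$ and $M\beta_l/b_l$ are integers.
\end{lemma}

\begin{proof}
After rescaling $q$ and $f$, we may assume that $P,Q,a_j,b_j$ in \eqref{sum} are integral. Splitting by signs, we may assume that $\mathcal P$ lies in the positive orthant. Triangulate the cone over $\mathcal P\times\{1\}$. This writes $\Z^p\cap\mathcal P$ as a disjoint union of $H^{O(1)}$ sets $n_0+\N g_1+\dots+\N g_{p'}$, with independent $g_i$ and all entries at most $H^{O(1)}$. So we may take the range of summation to be $\N^p$.

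The quadratic part $B(n,n)$ of $Q$ is then non-negative on the orthant. On each face $F$ of the standard simplex, choose a minimum point $w_F$ of this form with minimal support. It is the unique solution of a linear system of Lagrange equations, so it is rational of height $H^{O(1)}$. Minimality gives $B(w_F,w)\ge B(w_F,w_F)\ge0$ for $w\in F$. Coning each face $F$ from $w_F$ over its facets, recursively, covers the orthant by $O(1)$ simplicial cones on each of which the bilinear form $B$ is non-negative. We cut along their walls and decompose again. Now the range is $\N^p$ and
$$
Q(n)=\sum_{i\le j}B_{ij}n_in_j+\sum_il_in_i+Q(0),\qquad B_{ij}\ge0 .
$$
If $l_i\le0$, then $B_{ii}>0$. In this case we treat the values $n_i\le|l_i|$ separately and shift $n_i$ by $|l_i|+1$ in the rest of the sum. So we may assume that all $l_i>0$. To remove $P$, expand it in the products $\prod_i\binom{n_i+k_i}{k_i}$ and write $n_i$ as a sum of $k_i+1$ new variables.

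The $L_j$ have non-negative coefficients. We replace each finite product using
$$
(A;x)_L^{\varepsilon}=(A;x)_\infty^{\varepsilon}\sum_{k\ge0}E_k^{-\varepsilon}(x)A^kx^{Lk}.
$$
Apart from a monomial and some infinite products, each sum is now of the form
$$
\sum_{n\in\N^p}q^{\sum_{i\le j}B_{ij}n_in_j}\prod_iw_i(n_i)q^{l_in_i},\qquad B_{ij}\ge0,\quad l_i\ge1,
$$
where $\sum_nw_i(n)y^n$ is $(\zeta y;q^b)_\infty^{\pm1}$ or $(\zeta yq;q)_\infty/(\zeta y;q)_\infty$ for a root of unity $\zeta$.

Finally replace $q$ by $q^{t'}$, with one $t'$ exceeding every $2+2\sum B_{ij}$. Kronecker's identity states that
$$
\frac{(z,z,xy,z/xy;z)_\infty}{(x,z/x,y,z/y;z)_\infty}=\Big(\sum_{n,n'\ge0}-\sum_{n,n'<0}\Big)z^{nn'}x^ny^{n'}\qquad(|z|<|x|,|y|<1).
$$
Let $K(\xi,\xi')$ be its value at $z=q^{t'}$, $x=q\e(\xi)$, $y=q\e(\xi')$. For $B,n,n'\in\N$ we have
$$
q^{t'Bnn'}=q^{-Bn-n'}\int_{[0,1]^2}K(\xi,\xi')\,\e(-Bn\xi-n'\xi')\,d\xi\,d\xi'.
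$$
Insert this for each pair $i\le j$ and sum over $n$ under the integral. By the choice of $t'$, every power of $q$ in the resulting products is positive. Only $O(1)$ bases occur, and the orders of the roots of unity divide the product of the original denominators, so $M$ exists. To obtain the same $m'$ for all $\nu$, insert factors $(\e(\xi)q;q)_\infty$ in new variables $\xi$; these have integral $1$.
\end{proof}

The substitution $\tau\mapsto t\tau$ and its inverse preserve the five classes in Theorem \ref{main1}, and they multiply levels by at most $24t$. So \emph{from now on $f$ denotes the right side of \eqref{normal}, and we write $m$ for $m'$}. The coefficients of $f$ are cyclotomic integers, and its Galois conjugates have the same form with the same bounds.

\subsection{The quantum dilogarithm}
We need the following formula of Shintani \cite{Sh} and Faddeev \cite{Fa}, which is proved by summing residues:
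\begin{equation}\label{phi}
\Phi(w,\tau):=\frac{\left(\e(w/\tau);\e(-1/\tau)\right)_\infty}{\left(\e(w);\e(\tau)\right)_\infty}
=\exp\int_{\R+i0}\frac{e^{wt}}{(1-e^{-t})(1-e^{\tau t})}\,\frac{dt}{t}.
\end{equation}
The integral is holomorphic for $\re\tau>0$ and $-1<\re w<\re\tau$, including real $\tau$. Taking the contour along $\R$, with a semicircle of radius $\delta\le\frac12$ above $0$, gives
\begin{equation}\label{phibound}
|\log\Phi(w,\tau)|\le\delta^{-O(1)}\quad\text{if}\quad \re\tau\ge\delta,\quad |w|,|\tau|\le\delta^{-1},\quad \delta-1\le\re w\le\re\tau-\delta .
\end{equation}

\subsection{Three estimates}
Let $0<\delta\le1$ and $|x|\le e^{-\delta\im\tau}$. Expanding the logarithm gives
\begin{equation}\label{lambda}
\big|\log|(x;\e(\tau))_\infty|\big|\le\lambda(\tau,\delta):=\sum_{n\ge1}\frac{e^{-\delta n\im\tau}}{n\,|1-\e(n\tau)|}.
\end{equation}
The mean of $|1-\e(n\tau)|^{-1}$ on the line $\im\tau=y$ is $O(\log(2+1/y))$. Hence
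\begin{equation}\label{mean}
\int_0^1\lambda(x+iy,\delta)\,dx\ll\log^2\Big(2+\frac1{\delta y}\Big).
\end{equation}

\begin{lemma}\label{growth}
The following estimates hold, the last two as $y\to0^+$.
\begin{enumerate}
\item We have $\int_0^1\log^+|f(\e(x+iy))|\,dx\le H^{O(1)}\log^2(2+1/y)$.
\item For a reduced fraction $a/c$, we have $\log^+|f(\e(a/c+iy))|\le H^{O(1)}/(c^2y)+o(1/y)$.
\item For $|w-i|\le\frac12$, we have $\log^+|f(\e(\sqrt2+yw))|\le H^{O(1)}\log(1/y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{lambda}, $\log^+|f(q)|\le O(\log H)+m\sum_{b\mid M}\lambda(b\tau,1/M)$. Part (1) follows from \eqref{mean}. For (2), the terms of $\lambda(b\tau,1/M)$ with $c\nmid nb$ contribute $o(1/y)$. In the others $n$ is a multiple of $c/\gcd(b,c)$, and $|1-\e(nb\tau)|^{-1}\le1+1/(nby)$.

For (3) it is enough to bound $\big|\log|(\e(w_0);\e(\tau_0))_\infty|\big|$, where $\tau_0=b(\sqrt2+yw)$ with $b\mid M$, and $y/2\le\im w_0\le H^{O(1)}y$. We follow the nearest integer continued fraction of $\theta_0=b\sqrt2$. The absolute value of $(\e(w_j);\e(\tau_j))_\infty$ is unchanged by integer translations and by $(w_j,\tau_j)\mapsto(-\overline w_j,-\overline\tau_j)$. Applying the same operations to $\theta_j$ and $\tau_j$, we may assume that $-\frac12<\theta_j<0$. Put
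$$
\theta_{j+1}:=-1/\theta_j,\qquad\tau_{j+1}:=-1/\tau_j,\qquad w_{j+1}:=w_j\tau_{j+1},
$$
where $w_j$ is first changed by an integer so that $-\frac12\le\re w_{j+1}\le\re\tau_{j+1}-\frac12$. The ratio of the products at steps $j$ and $j+1$ is $\Phi(w_{j+1},\tau_{j+1})$.

The distance from $nb\sqrt2$ to $\Z$ is $\gg1/(nb)$, so $2<\theta_{j+1}\le B$ with $B=O(b)$. Stop at the first $J$ with $|\tau_J-\theta_J|>(10B)^{-2}$. Each step multiplies $|\tau_j-\theta_j|$ by a factor between $3$ and $2B^2$, so $J\ll\log(1/y)$ and $\re\tau_{j+1}>1.9$. Writing $w_j=s_j+s'_j\tau_j$ with $s_j,s_j'$ real, we find that $|s'_{j+1}|=|s_j|\le1+|s'_j|/1.9$. Thus $|w_{j+1}|\le H^{O(1)}$, and \eqref{phibound} bounds the logarithm of each ratio by $H^{O(1)}$.

It remains to estimate the last product. Each step multiplies $\im\tau_j/|\tau_j-\theta_j|$ by $1+O(|\tau_{j+1}-\theta_{j+1}|)$, so $\im\tau_J\gg B^{-2}$. Hence $(w_J,\tau_J)$ lies in a compact subset of $\C\times\H$ independent of $y$. The last product is therefore comparable to $\min(\frac14,\epsilon)$, where $\epsilon$ is the distance from $w_J$ to its nearest zero. If $\epsilon<\frac14$, then pulling that zero back through the steps keeps it in the strips where $\Phi$ is holomorphic. This gives a zero of the first product within $\epsilon$ of $w_0$, and so $\epsilon\ge\im w_0\ge y/2$.
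\end{proof}

\section{An approximate linear relation}
\subsection{The dual series}
Fix a term $\nu$ of \eqref{normal}. For $j\in\Z^m$ and $\xi\in\R^d$, put $s_l:=v_l\cdot\xi+\beta_l+j_l$. Call $(\nu,j)$ \emph{admissible} if some $\xi\in[0,2]^d$ gives $0<s_l<a_l+1$ for all $l$. There are at most $H^{O(1)}$ admissible pairs.

Let $u:=\e(\tau/M)$ and $c_l:=M/b_l$, and let $W$ be the matrix with columns $c_lv_l$. For $k\in\Z^d$ define
\begin{equation}\label{dual}
F_{\nu,j,k}(u):=\sum_{\substack{n\in\N^m\\Wn=k}}\ \prod_{l=1}^mE^{\varepsilon_l}_{n_l}(u^{c_l})\,t_l^{n_l},\qquad t_l:=\e(-a_l/b_l)\,u^{c_l(\beta_l+j_l)}.
\end{equation}
When all $s_l>0$, \eqref{euler} gives the absolutely convergent expansion
\begin{equation}\label{dualgf}
\prod_{l=1}^m\Big(\e\Big(\frac{s_l\tau-a_l}{b_l}\Big);\e\Big(\frac{\tau}{b_l}\Big)\Big)_\infty^{\varepsilon_l}=\sum_{k\in\Z^d}F_{\nu,j,k}(u)\,\e\Big(\frac{k\cdot\xi\,\tau}{M}\Big).
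\end{equation}
In particular \eqref{dual} converges for $0<|u|<1$ if $(\nu,j)$ is admissible. A \emph{combination of size $L$} is a linear combination of the $F_{\nu,j,k}$, with $(\nu,j)$ admissible and $|k|:=\max|k_i|\le L$, whose coefficients are polynomials in $\C[u]$ of degree at most $L$.

The next lemma is proved by a count of the kind used in Sister Celine's method \cite{WZ}. What matters is that $r$ does not depend on $L$.

\begin{lemma}\label{rank}
There is a positive integer $r\le H^{O(1)}$ with the following property. For every $L\ge1$, any combinations $G_0,\dots,G_r$ of size $L$ satisfy a relation $\sum_iP_i(u)G_i(u)=0$, where the $P_i$ are polynomials of degree at most $(HL)^{O(1)}$, not all zero.
\end{lemma}

\begin{proof}
Insert $X^n=X_1^{n_1}\cdots X_m^{n_m}$ in the summand of \eqref{dual}, and call the new summand $T_nX^n$. This defines series $F_{\nu,j,k}(u,X)$ and $G_i(u,X)$ in $\C(u)[[X]]$. With $E^\pm_n:=0$ for $n<0$, we have for $n,p\in\N$
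$$
E^-_{n-p}(x)=E^-_n(x)\prod_{0\le i<p}\left(1-x^{n-i}\right),\qquad E^+_{n-p}(x)=E^+_n(x)\prod_{0\le i<p}\left(x-x^{1+i-n}\right).
$$
Hence for $p\in\{0,\dots,L\}^m$ and $|k|\le L$, the series $X^pF_{\nu,j,k}(u,X)$ is a linear combination of the series
$$
S_{k',g}:=\sum_{\substack{n\in\N^m\\Wn=k'}}T_nX^nu^{g\cdot n},\qquad k'\in\Z^d,\quad g\in\Z^m,\quad|k'|,|g|\le H^{O(1)}L .
$$
The coefficients are Laurent polynomials in $u$ of degree at most $(HL)^{O(1)}$.

Let $d'$ be the rank of $W$. At most $(H^{O(1)}L)^{d'}$ values of $k'$ give a non-empty sum. If $g-g'$ is orthogonal to $\ker W$, then $(g-g')\cdot n$ is constant on the set $Wn=k'$, and this constant is at most $(HL)^{O(1)}$ in size by Cramer's rule. So $S_{k',g}$ and $S_{k',g'}$ differ by a power of $u$ with exponent of that size. Since $\ker W$ has a basis of integer vectors of size $H^{O(1)}$, the $g$ fall into at most $(H^{O(1)}L)^{m-d'}$ such classes. Summing over the admissible pairs, we need at most $rL^m$ of the series $S_{k',g}$, with $r\le H^{O(1)}$.

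There are $(r+1)(L+1)^m>rL^m$ series $X^pG_i(u,X)$. Cramer's rule gives a non-trivial relation
$$
\sum_iP_i(u,X)\,G_i(u,X)=0
$$
with polynomials $P_i$ of degree at most $(HL)^{O(1)}$. Since the inequalities $s_l>0$ are strict, the $G_i(u,X)$ converge near $X=(1,\dots,1)$ for each $0<|u|<1$. Expand the $P_i$ about this point and choose a monomial of least degree occurring in one of them. Its coefficient in the relation is a relation of the required form.
\end{proof}

\subsection{Modular translates of $f$}
Fix $r$ as in Lemma \ref{rank}. For $0\le i\le r$ put
$$
x_i:=(i+1)M,\qquad f_i(z):=f\Big(\e\Big(\frac{-1}{x_i+z}\Big)\Big).
$$
At $\tau=x_i+z$ we have $u=\e(z/M)$, whatever the value of $i$. We also put $\Lambda(z):=m\sum_{b\mid M}\lambda(z/b,1/x_r)$. By \eqref{mean},
\begin{equation}\label{Lmean}
\int_0^1\Lambda(x+iy)\,dx\le H^{O(1)}\log^2(2+1/y).
\end{equation}

\begin{theorem}\label{relation}
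There is $\rho$ with $H^{-O(1)}\le\rho\le\frac12$ such that the following holds. For every integer $D\ge2$ there are polynomials $P_0,\dots,P_r$ of degree at most $(HD)^{O(1)}$, not all zero, with
\begin{equation}\label{approx}
\Big|\sum_{i=0}^rP_i(u)f_i(z)\Big|\le e^{\Lambda(z)-D}\max_i|P_i(u)|\qquad(z\in\H,\ |z|\le\rho).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{rank} it suffices to approximate each $f_i$, within $e^{\Lambda(z)-D}/(r+1)$, by a combination of size $(HD)^{O(1)}$. Fix $i$ and put $\tau=x_i+z$.

Fix a smooth increasing function $\phi$ which is $0$ on $(-\infty,0]$, is $1$ on $[1,\infty)$, and satisfies $|\phi^{(n)}|\le (2n)^{O(n)}$. A normalized primitive of $\exp(-1/(s(1-s)))$ will do. For $\delta>0$, the function
$$
\phi\Big(\frac{s-s_0}{\delta}\Big)-\phi\Big(\frac{s-s_0-1}{\delta}\Big)
$$
is supported in $[s_0,s_0+1+\delta]$, and its integer translates sum to $1$. Let $\chi_0$ be this function for $s_0=0$ and $\delta=1$. Let $\chi_l$ be this function for $s_0=(a_l-\frac34)/x_i$ and $\delta=1/(2x_i)$. On the support of $\chi_l$ we have
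\begin{equation}\label{support}
\frac1{4x_r}\le s<a_l+1,\qquad-\frac34\le sx_i-a_l\le x_i-\frac14 .
\end{equation}

Evaluate \eqref{normal} at $q=\e(-1/\tau)$. Unfold each integral to $\R^d$ using $\chi_0$, and multiply the $l$th factor by $1=\sum_{j_l}\chi_l(s_l)$. Then apply \eqref{phi} to every factor and use \eqref{dualgf}. We obtain
\begin{equation}\label{expand}
f_i(z)=\sum_{\nu,j}\sum_{k\in\Z^d}F_{\nu,j,k}(u)\int_{\R^d}\omega_{\nu,j}(\xi,z)\,\e\Big(\frac{k\cdot\xi\,\tau}{M}\Big)d\xi,
\end{equation}
where $(\nu,j)$ runs over the admissible pairs and
$$
\omega_{\nu,j}(\xi,z):=C_\nu\,\e(-e_\nu/\tau)\,\chi_0(\xi_1)\cdots\chi_0(\xi_d)\prod_{l=1}^m\chi_l(s_l)\,\Phi\Big(\frac{s_l\tau-a_l}{b_l},\frac\tau{b_l}\Big)^{\varepsilon_l}.
$$
By \eqref{support}, the bound \eqref{phibound} applies with $\delta=H^{-O(1)}$ when $|z|\le\rho_0$ and $s_l$ is a complex number within $\rho_0$ of the support of $\chi_l$. Here $\rho_0=H^{-O(1)}$ is small and independent of $i$. So $\omega_{\nu,j}$ is holomorphic on the whole disc $|z|\le\rho_0$. By Cauchy's estimates, its $n$th derivative in any coordinate of $\xi$ is at most $\exp(H^{O(1)})(Hn)^{O(n)}$ there.

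Each term on the right of \eqref{dualgf} is a Fourier coefficient of the function of $\xi'\in[0,1]^d$ obtained by multiplying the first argument of the $l$th factor by $\e(c_lv_l\cdot\xi')$. By \eqref{lambda} and \eqref{support}, such a term is at most $e^{\Lambda(z)}$ on the support of $\omega_{\nu,j}$. Integrating by parts $n$ times, we bound the term of \eqref{expand} with index $k\ne0$ by
$$
\exp\left(\Lambda(z)+H^{O(1)}\right)\left((Hn)^{O(1)}/|k|\right)^n.
$$
Take $n=D+H^{O(1)}$ and then $L=(HD)^{O(1)}$ large enough. The terms with $|k|>L$ then contribute at most $e^{\Lambda(z)-D}/(2r+2)$.

For $|k|\le L$ we have $|F_{\nu,j,k}(u)|\le\exp(\Lambda(z)+O(L))$. The integral in \eqref{expand} is a holomorphic function of $u$ for $|u-1|\le\rho_0/M$, and it is bounded there by $\exp(H^{O(1)}L)$. For $|z|\le\rho:=\rho_0/100$, the point $u$ lies in the disc of half this radius. Replacing each integral by its Taylor polynomial of a suitable degree $(HD)^{O(1)}$ therefore causes a further error of at most $e^{\Lambda(z)-D}/(2r+2)$.
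\end{proof}

We shall use Theorem \ref{relation} together with the fact that polynomials vary slowly near most points.

\begin{lemma}\label{slow}
Let $I\subset[0,\frac12]$ have measure at least $\epsilon>0$. Given finitely many non-zero polynomials with at most $Z\ge1$ zeros in all, there is $x\in I$ such that each of them satisfies
$$
P(\e(z/M))=P(\e(x/M))\left(1+O(Z^2|z-x|/\epsilon)\right)\neq0
$$
whenever $Z^2|z-x|/\epsilon$ is smaller than an absolute constant.
\end{lemma}

\begin{proof}
The $x\in[0,\frac12]$ for which $\e(x/M)$ lies within $\epsilon/(MZ)$ of a zero have measure at most $\epsilon/2$. Choose any other $x\in I$ and factor $P$.
\end{proof}

\section{The order of vanishing}
In this section we deduce Theorem \ref{main3}. Suppose that $f=a_Nq^N+\cdots$ with $a_N\ne0$. Passing to a Galois conjugate, we may assume that $|a_N|\ge1$. It suffices to reach a contradiction when $N\ge3$ exceeds a sufficiently large power of $H\log N$.

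Put $G(\tau):=\log|q^{-N}f(q)|$. The mean of $G$ on each horizontal line is at least $\log|a_N|\ge0$. The mean of $\max(G,0)$ does not increase with $\im\tau$, since this function is subharmonic in $q$. Applying Lemma \ref{growth}(1) at height $1/N$, we get
\begin{equation}\label{jensen}
\int_0^1|G(x+iy)|\,dx\le H^{O(1)}\log^2N\qquad(y\ge1/N).
\end{equation}

Let $K$ be a parameter with $(x_r+1)^2\le K\le(H\log N)^{O(1)}$. Consider the rectangle of points $z=x+iy$ with $0\le x\le\rho/2$ and $K/N\le y\le2K/N$. The map $z\mapsto-1/(x_i+z)$ sends it into $[-1,0]\times[1/N,2K/N]$, with Jacobian at least $(x_r+1)^{-4}$. By \eqref{Lmean} and \eqref{jensen}, the mean over the rectangle of
$$
\Lambda^*(z):=\Lambda(z)+\sum_{i=0}^r\Big|G\Big(\frac{-1}{x_i+z}\Big)\Big|
$$
is at most some $B=H^{O(1)}\log^2N$ which does not depend on $K$. We take $B\ge r+1$. The set $I$ of those $x$ for which the mean in $y$ is at most $2B$ has measure at least $\rho/4$.

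Apply Theorem \ref{relation} with $D=\lceil13K+9B\rceil$, and choose $x\in I$ by Lemma \ref{slow} for the non-zero $P_i$. Call $y\in[K/N,2K/N]$ \emph{good} if $\Lambda^*(x+iy)\le4B$. The good $y$ have measure at least $K/(2N)$. For good $y$ we have
$$
|f_i(z)|\ge e^{-4\pi K-4B}\ge2e^{\Lambda(z)-D}
$$
for all $i$, so \eqref{approx} gives $|\sum_iP_if_i|\le\frac12\max_i|P_if_i|$. Hence two of the non-zero numbers $|P_i(u)f_i(z)|$ are within a factor $2r$ of each other.

On the other hand, since $N$ is large we have, for good $y$ and $P_i\ne0$,
$$
\log|P_i(u)f_i(z)|=\log|P_i(\e(x/M))|-\frac{2\pi Ny}{(x_i+x)^2}+O(B).
$$
The main terms are linear in $y$, and their slopes differ pairwise by at least $N(x_r+1)^{-3}$. So the good $y$ lie in at most $(r+1)^2$ intervals of length $O(B(x_r+1)^3/N)$. This gives $K\ll(r+1)^2(x_r+1)^3B$, which is false when $K$ is a large multiple of the right side. Theorem \ref{main3} follows.

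\section{Completions}
Let $\X$ be the space of mixed quasimock theta functions. Give $E_2$ and $\delta_q$ weight $2$, and let $\X_k$ be the span of the terms in \eqref{mixed} of total weight $k$. We complete these functions as usual, but we replace $\overline\tau$ by an independent variable $\sigma$ on the boundary of $\H$.

For $\gamma=\sm abcd\in\SL_2(\R)$, write $(F|\gamma)(\tau,\sigma):=(c\tau+d)^{-k}F(\gamma\tau,\gamma\sigma)$ in weight $k$. We say that $F$ has \emph{level} $N$ if $24\mid N$ and $F(\tau,\sigma)/\eta(\tau)^{2k}$ is invariant under $\Gamma(N)$. Up to sign, $F|\gamma$ then depends only on the class of $\gamma\in\SL_2(\Z)$ modulo $N$. We put $S:=\sm0{-1}10$, $T:=\sm1101$ and $T':=\sm1011$.

Every $\varphi\in\X_k$ has a \emph{completion} $\widehat\varphi$. This is a continuous function on $\H\times\mathbb P^1(\R)$, holomorphic in $\tau$, of weight $k$ and some level, with $\widehat\varphi(\tau,\infty)=\varphi(\tau)$. A modular form is its own completion, completions multiply, and
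$$
\widehat E_2=E_2+\frac6{\pi i(\tau-\sigma)},\qquad\widehat\mu=\mu+R_g,\qquad\widehat{\delta_q\varphi}=\D\widehat\varphi:=\Big(\delta_q+\frac{k}{2\pi i(\tau-\sigma)}\Big)\widehat\varphi .
$$
The operator $\D$ commutes with $|\gamma$. The transformation law of $\widehat\mu$ holds for $\sigma=\overline\tau$, hence for $\im\sigma<0$ by analytic continuation, and hence on the boundary. Continuity up to the boundary follows from dominated convergence in \eqref{Rg}. Indeed $g(w)=O_g((\im w)^{-3/4})$ near $\R$, while at $i\infty$ the function $g$ is bounded, and decays exponentially if $\kappa=\frac12$.

The completion is unique, because the orbit of $\infty$ under $\Gamma(N)$ is dense. By the level of $\varphi$ we mean that of $\widehat\varphi$. For $\gamma\in\SL_2(\Z)$ we put $\varphi^\gamma:=(\widehat\varphi|\gamma)(\tau,\infty)\in\X_k$. If $\mu$ has shadow $g$, then $\mu^\gamma$ is a mock theta function, and its shadow $g^\gamma$ is a non-zero constant multiple of $g|\sm a{-b}{-c}d$.

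\begin{lemma}\label{zoom}
The sum $\X=\sum_k\X_k$ is direct. Moreover, let $\varphi_1,\dots,\varphi_s$ be linearly independent, with $\varphi_p\in\X_{k_p}$. Let $x+iy$ run through a sequence in $\H$ whose image in $\SL_2(\Z)\backslash\H$ is relatively compact. Then along a subsequence the functions $w\mapsto y^{k_p/2}\varphi_p(x+yw)$ converge locally uniformly on $\H$, and their limits are linearly independent.
\end{lemma}

\begin{proof}
Let $N$ be a common level. Write $y^{-1/2}\sm yx01=\gamma\gamma'$, with $\gamma\in\Gamma(N)$ and $\gamma'$ in a fixed compact subset of $\SL_2(\R)$. Then $y^{k_p/2}\varphi_p(x+yw)$ equals $(\widehat\varphi_p|\gamma')(w,\infty)$, up to a constant of absolute value $1$. Along a subsequence $\gamma'\to\gamma_0$ and the functions converge. Put $\tau=\gamma_0w$ and $\sigma=\gamma_0\infty$. Up to non-zero constants, the limits are $\varphi_p(\tau)$ if $\sigma=\infty$, and $(\tau-\sigma)^{k_p}\widehat\varphi_p(\tau,\sigma)$ otherwise.

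In the first case there is nothing more to prove. In the second, suppose that the limits satisfy a non-trivial linear relation. Replace $\tau$ by $\tau+nN$ and let $n\to\infty$. Since
$$
\widehat\varphi_p(\tau+nN,\sigma)=\widehat\varphi_p(\tau,\sigma-nN)\longrightarrow\varphi_p(\tau),
$$
the terms of largest weight give a non-trivial relation between the $\varphi_p$, which is impossible.

Finally, suppose that $\sum_k\varphi_k=0$ with $\varphi_k\in\X_k$, and let $k$ be maximal with $\varphi_k\ne0$. Evaluate at $\sqrt2+yw$, multiply by $y^{k/2}$ and let $y\to0$. As $\sqrt2$ is badly approximable, the case $s=1$ applies to each term. It gives a non-zero limit, a contradiction.
\end{proof}

Call an expression \eqref{mixed} \emph{reduced} if, for each $n$, the shadows $g_j$ of the $\mu_j$ with $n_j=n$ are linearly independent. Every $\varphi\in\X$ has a reduced expression, since a mock theta function with shadow zero is a modular form.

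\begin{lemma}\label{mordell}
Let $\sigma\in\Q$ and let the pairs $(n_j,g_j)$ come from a reduced expression. Put $R_0:=1$ and $R_j:=\D^{n_j}R_{g_j}(\tau,\sigma)$.
\begin{enumerate}
\item Any non-trivial linear combination of the functions $(\tau-\sigma)^lR_j$, with $l\in\frac12\Z$, is asymptotic to a non-zero multiple of a power of $\tau$ as $\tau\to\infty$ in $\H$.
\item Let $A_1,\dots,A_s$ be such combinations, let $\zeta_1,\dots,\zeta_s$ be roots of unity, and let $N\ge1$. Suppose that the $A_p$ sharing a value of $\zeta_p$ are linearly independent. Then the functions $\zeta_p^{\tau/N}A_p(\tau)$ are linearly independent over the meromorphic functions of period $N$. Equivalently, by Casorati's criterion, $\det\left(\zeta_p^{\,n}A_p(\tau+nN)\right)_{1\le n,p\le s}$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put $X=-i(\tau-\sigma)$ and write $g(-\sigma+it)=b(0)+\sum_{\lambda>0}b(\lambda)e^{-\lambda t}$. Then
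$$
R_g(\tau,\sigma)=i\int_0^\infty g(-\sigma+it)(X+t)^{-\kappa}\,dt .
$$
The term $b(0)$ occurs only for $\kappa=\frac32$ and gives a multiple of $X^{-1/2}$. By the binomial theorem, $(d/dX)^nR_g$ has an asymptotic expansion in the powers $X^{-p}$ with $p\in\frac12+\Z$. For large $p$ the coefficient is
$$
i(-1)^{p-\kappa}\frac{\Gamma(p)}{\Gamma(\kappa)}\sum_{\lambda>0}b(\lambda)\lambda^{\kappa+n-1-p}.
$$

We must show that a non-trivial combination has a non-zero expansion. The operator $\D^n$ is a constant times $(d/dX)^n$ plus terms of lower order with coefficients in $\C[1/X]$. Looking at the largest $n_j$ that occurs, we see that it suffices to treat ordinary derivatives. So suppose that $\sum_{l}\sum_{j\ge1}C_{l,j}X^l(d/dX)^{n_j}R_{g_j}$ has a terminating expansion. Separating the classes of $l$ modulo $1$ and multiplying by a power of $X$, we may assume that $l\in\N$. For all large $p$ we get
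$$
\sum_{\lambda>0}\lambda^{-p}\sum_l\frac{\Gamma(p+l)}{\Gamma(p)}(-\lambda)^{-l}B_l(\lambda)=0,\qquad B_l(\lambda):=\sum_jC'_{l,j}\,b_j(\lambda)\lambda^{\kappa_j+n_j-1},
$$
where $C'_{l,j}=\pm C_{l,j}/\Gamma(\kappa_j)$. If some $B_l(\lambda)$ were non-zero, the least such $\lambda$ would dominate as $p\to\infty$. So all $B_l(\lambda)$ vanish.

The exponents $\lambda$ lie in finitely many disjoint sets $\{\lambda_0v^2:v=1,2,\dots\}$. On such a set, $b_j(\lambda)\lambda^{\kappa_j+n_j-1}$ is $v^{2n_j+\kappa_j-1/2}$ times a periodic function of $v$. This power of $v$ determines $(n_j,\kappa_j)$. Hence the sum of $C'_{l,j}g_j$ over the $j$ with given $(n_j,\kappa_j)$ is constant, and therefore zero. So all $C_{l,j}$ vanish, which proves (1).

For (2), evaluate a relation at $\tau+nN$, with $\tau$ fixed and generic, and let $n\to\infty$. By (1), the terms of largest growth give $\sum_\zeta C_\zeta\zeta^n\to0$, with distinct roots of unity $\zeta$ and non-zero $C_\zeta$. This is impossible.
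\end{proof}

Now let $\varphi=\sum_k\varphi_k$, with $\varphi_k\in\X_k$, be given by a reduced expression. Put $U_0:=1$ and $U_j:=\delta_q^{n_j}\mu_j$, and write $\varphi_k=\sum_jh_{k,j}U_j$ with $h_{k,j}$ homogeneous. Fix $\gamma=\sm{*}{*}cd\in\SL_2(\Z)$, and form the $R_j$ with the shadows $g_j^\gamma$. Expanding in powers of $1/(\tau-\sigma)$ gives
$$
\widehat\varphi_k|\gamma=\widehat h_{k,0}|\gamma+\sum_{j\ge1}\big(\widehat h_{k,j}|\gamma\big)\big(\D^{n_j}\mu_j^\gamma+R_j\big)=\sum_{a\ge0}\sum_{j\ge0}(\tau-\sigma)^{-a}\psi^\gamma_{k,a,j}(\tau)R_j .
$$
Here $\psi^\gamma_{k,a,j}\in\X$ is homogeneous, of weight $k-2a$ minus the weight of $U_j$. We have $\psi^\gamma_{k,0,0}=\varphi_k^\gamma$. For $j\ge1$, the function $\psi^\gamma_{k,a,j}$ is a non-zero constant times the $a$th derivative of $h^\gamma_{k,j}$ with respect to $E_2$. If $c>0$, then taking $\sigma=-d/c$ gives
\begin{equation}\label{transform}
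\varphi(\gamma\tau)=\sum_{l,j}(\tau-\sigma)^lR_j\,\Psi_{l,j}(\tau),\qquad\Psi_{l,j}:=\sum_{k-a=l}c^k\psi^\gamma_{k,a,j}.
\end{equation}
The terms of $\Psi_{l,j}$ have distinct weights.

If $\varphi=0$, then all $\Psi_{l,j}$ vanish by Lemma \ref{mordell}(2), and so all $h_{k,j}$ vanish. It follows that the tensor
$$
\sum_{j\ge1}h_j\otimes(n_j,g_j)
$$
depends only on $\varphi$. Here $(n,g)$ denotes $g$ in the $n$th summand of a direct sum of copies of the space of unary theta series. We call this tensor the \emph{symbol} of $\varphi$.

\section{The weight, the level and the shadows}
Throughout this section we assume that $\varphi:=q^\alpha f(q)$ lies in $\X$, and we fix a reduced expression for it. Let $V$ be spanned by the functions $\psi^S_{k,a,j}$ and their translates by multiples of $M$. It is finite-dimensional. It is also the direct sum of the subspaces $V_{w,\zeta}$ of weight $w$ on which $\tau\mapsto\tau+M$ acts by the root of unity $\zeta$.

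\begin{lemma}\label{small}
At most $r$ values of $\zeta$ occur in $V$, and $\dim V_{w,\zeta}\le r$.
\end{lemma}

\begin{proof}
Choose a basis of $V$ made up of elements $\omega_p\in V_{w_p,\zeta_p}$. By \eqref{transform} with $\gamma=S$,
$$
\varphi(-1/\tau)=\sum_pA_p(\tau)\,\omega_p(\tau),
$$
where the $A_p$ are combinations of the functions $\tau^lR_j$. The projections of the $\Psi_{l,j}$ span $V_{w,\zeta}$, so the $A_p$ belonging to one $V_{w,\zeta}$ are linearly independent. By \eqref{Rg}, the $A_p$ continue holomorphically to $\re\tau>0$. We have
$$
f_i(z)=\sum_p\mathbf A_{i,p}(z)\,\omega_p(z),\qquad\mathbf A_{i,p}(z):=\e\Big(\frac{\alpha}{x_i+z}\Big)\zeta_p^{\,i+1}A_p(x_i+z).
$$

Suppose that the lemma fails. Then the matrix $\mathbf A(z)$ has generic rank $r+1$, by Lemma \ref{mordell}(2). In the rest of the proof, constants may depend on $\varphi$ and the basis. Choose a real $z_0\in(0,\rho)$ at which the rank is $r+1$. On a small disc about $z_0$, the matrix $\mathbf A$ is within $e^{-D}$ of a matrix $\mathbf A_D$ of polynomials in $u$ of degree $O(D)$. Let $P$ be the row vector of Theorem \ref{relation}, and put $Q:=P\mathbf A_D$. For large $D$ we have $\|Q(u)\|\gg\|P(u)\|$ on the disc. So $Q\ne0$, and on the upper half of the disc
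\begin{equation}\label{Qrel}
\Big|\sum_pQ_p(u)\,\omega_p(z)\Big|\ll e^{-D}\Big(e^{\Lambda(z)}+\max_p|\omega_p(z)|\Big)\|Q(u)\| .
\end{equation}

Let $y\to0$ and take $D=\lceil\log^3(1/y)\rceil$. We choose $x$, depending on $y$, in a fixed small interval about $z_0$ so that:
\begin{enumerate}
\item the point $x+iy$ stays in a fixed compact subset of $\SL_2(\Z)\backslash\H$;
\item the integral of $\Lambda(x+yw)$ over the disc $|w-i|\le\frac12$ is $O(\log^2(1/y))$;
\item for $z=x+yw$ with $|w-i|\le\frac12$, we have $Q_p(u)=Q_p(\e(x/M))(1+o(1))$, and these values are not all zero.
\end{enumerate}
To see that this is possible, note that a point $x+iy$ equivalent to one of height greater than $B$ has $|cx+d|\le\sqrt{y/B}$ for some integers $d$ and $1\le c\le(By)^{-1/2}$. These $x\in[0,1]$ have measure $O(1/B)$. So with suitable constants (1) excludes at most a quarter of the interval. By \eqref{Lmean}, so does (2). Lemma \ref{slow} then gives (3), since $\deg Q_p\le D^{O(1)}$.

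Scale $Q$ so that the numbers $C_p:=Q_p(\e(x/M))y^{-w_p/2}$ satisfy $\max_p|C_p|=1$. Pass to a subsequence along which the $C_p$ converge and the conclusion of Lemma \ref{zoom} holds for the $\omega_p$. At $z=x+yw$, both $\|Q(u)\|$ and the $|\omega_p(z)|$ are bounded by a fixed power of $1/y$. By (2), the right side of \eqref{Qrel} tends to $0$ in measure on $|w-i|\le\frac12$. The left side is
$$
\Big|\sum_pC_p(1+o(1))\,y^{w_p/2}\omega_p(x+yw)\Big| .
$$
In the limit we get a non-trivial relation between linearly independent functions, a contradiction.
\end{proof}

To pass from few eigenvalues to a small level, we use the fact that faithful representations of $\SL_2(\Z/n\Z)$ are large, in the manner of Sarnak and Xue \cite{SX}.

\begin{lemma}\label{group}
Let $v$ be a vector in a finite-dimensional complex representation of $\SL_2(\Z/N\Z)$. Suppose that $v$ is a sum of at most $K$ eigenvectors of $T$, and also of at most $K$ eigenvectors of $T'$. Then each isotypic component of $v$ is fixed by $\Gamma(n)$ for some $n\ll K^5$.
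\end{lemma}

\begin{proof}
Equivariant projections preserve the hypothesis. So let $v\ne0$ lie in an irreducible unitary representation $\pi$, and let $n$ be minimal such that $\pi$ factors through $G=\SL_2(\Z/n\Z)$. Expand $\langle v,v\rangle$ using the two decompositions and apply the Cauchy--Schwarz inequality. This gives eigenprojections $\Pi$ of $T$ and $\Pi'$ of $T'$ with $\|\Pi'\Pi\|\ge1/K$.

The operator $\Pi\Pi'\Pi$ is an average of the $\pi(T^aT'^cT^b)$ over $a,b,c$ modulo $n$, with weights of absolute value $1$. The product $T^aT'^cT^b$ determines $c$ and arises from at most $\gcd(c,n)$ triples. Plancherel's formula therefore gives
$$
K^{-4}\dim\pi\le\|\Pi\Pi'\Pi\|^2\dim\pi\le|G|\,n^{-4}\sum_{c\bmod n}\gcd(c,n)\le d(n),
$$
where $d(n)$ is the number of divisors of $n$.

If $n$ is a power of a prime $p$, then the conjugates of $T^{n/p}$ generate the kernel of reduction modulo $n/p$. So $\pi(T)$ has an eigenvalue $\zeta$ of order $n$. Conjugating by diagonal matrices shows that $\zeta^{a^2}$ is an eigenvalue for every unit $a$, and hence $\dim\pi\ge n/8$. In general $\pi$ is a tensor product over the primes dividing $n$, so $\dim\pi\ge n/d(n)^3$. Thus $n\le K^4d(n)^4$.
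\end{proof}

Next we bound the poles. The \emph{order} of an element of $\X$ is the least exponent in its $q$-expansion.

\begin{lemma}\label{poles}
There is a positive integer $B_0\le H^{O(1)}$ such that every $\psi^\gamma_{k,a,j}$ has order at least $-B_0$.
\end{lemma}

\begin{proof}
Let $c>0$ and take $\tau=\sigma+it$ in \eqref{transform}, so that $\gamma\tau=\gamma\infty+i/(c^2t)$. If $-\beta$ is the least order of the $\Psi_{l,j}$, then Lemma \ref{mordell}(1) gives $\log|\varphi(\gamma\tau)|=2\pi\beta t+o(t)$ as $t\to\infty$. By Lemma \ref{growth}(2), $\beta\le B_0$ for some $B_0\le H^{O(1)}$ independent of $\gamma$.

Now let $\gamma$ vary in one class modulo a common level of the $h_{k,j}$ and $\mu_j$. The $\psi^\gamma_{k,a,j}$ change only by signs, so they are the same for infinitely many $c>0$. Each Fourier coefficient of $\Psi_{l,j}$ is then a Laurent polynomial in $\sqrt c$. For exponents below $-B_0$ it has infinitely many zeros, so each of its terms vanishes.
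\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $\varphi(\tau+1)=\e(\alpha)\varphi(\tau)$, the same holds for each $\varphi_k$. By Lemma \ref{small}, $\varphi_k^S\in V$ is a sum of at most $rM$ eigenfunctions of $T$. As completions are unique, Lemma \ref{group} applies to $\widehat\varphi_k/\eta^{2k}$ with $K=rM$. The isotypic components are linear combinations of translates of this function. So $\varphi_k$ is a sum of elements of $\X_k$ of level at most $H^{O(1)}$.

Let $k$ be the largest weight with $\varphi_k\ne0$. By Lemma \ref{zoom}, $y^{k/2}\varphi(\sqrt2+yw)$ has a non-zero limit along some sequence $y\to0$. Lemma \ref{growth}(3) then gives $k\le H^{O(1)}$.

For the lower bound, let $j\ge1$ and write $h_{k,j}$ as a polynomial in $E_2$. By Lemma \ref{poles} and descending induction on the power of $E_2$, each coefficient becomes holomorphic at the cusps after multiplication by $\eta^{24B_0}$. So a non-zero $h_{k,j}$ has weight at least $-12B_0$, and
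\begin{equation}\label{nbound}
2n_j\le k+12B_0\qquad\text{if } j\ge1 \text{ and } h_{k,j}\ne0 .
\end{equation}
If $h_{k,j}=0$ for all $j\ge1$, the same argument applies to $h_{k,0}$. In either case $\varphi_k\ne0$ implies $k\ge-12B_0$.
\end{proof}

A mixed form can have much smaller level than its shadows, so we need one more step.

\begin{lemma}\label{shadows}
One can compute from $f$ an integer $N$ such that every $\varphi_k$ has level $N$ and the symbol of $\varphi$ can be written using only shadows of level $N$.
\end{lemma}

\begin{proof}
By the preceding proof, the $\varphi_k$ have a computable common level $N_1$. Fix $k$, $n$ and $\kappa$, and consider the part $\sum_jh_{k,j}\otimes g_j$ of the symbol with $n_j=n$ and $\mu_j$ of weight $\kappa$. Let $Y$ be the smallest space of shadows needed to write this tensor. The corresponding $h^S_{k,j}$ lie in $V$ and have one weight, so $\dim Y\le r^2$ by Lemma \ref{small}.

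For $\gamma\in\Gamma(N_1)$ we have $\varphi_k^\gamma=\pm\varphi_k$. Since the symbol is well defined, $Y$ is stable under $\Gamma(N_1)$. In particular it is stable under $T^{N_1}$ and $T'^{N_1}$. Hence for $g\in Y$, Lemma \ref{group} applies to $g/\eta^{4-2\kappa}$ with $K=r^2N_1$.
\end{proof}

\section{The algorithm}
We first show that all shadows of a given level come from an explicit finite list of series.

\begin{lemma}\label{list}
Given $N$, one can compute finitely many mock theta functions, each a $q$-hypergeometric series, such that every unary theta series of level $N$ is a linear combination of their shadows. One can also compute a level for them and a bound for their poles at the cusps.
\end{lemma}

\begin{proof}
Write a unary theta series $g$ of level $N$ as
$$
g=\sum_t\sum_{n\in\Q}\chi_t(n)n^\nu q^{tn^2/2}.
$$
Here $t$ runs over squarefree positive integers, and $\chi_t$ is a periodic function of parity $(-1)^\nu$ supported on a lattice in $\Q$. All exponents of $g$ lie in $\frac1N\Z$, so $\chi_t$ is supported on $\frac1N\Z$. By Poisson summation, $g|S$ has a similar expansion, with the Fourier transform $\widehat\chi_t$ and the exponents $t(n/t)^2/2$. So $\widehat\chi_t$ is supported on $\frac tN\Z$, and $\chi_t$ has period $N/t$. If $\chi_t\ne0$, this forces $t\mid N^2$. Thus $g$ is a combination of the $\Theta_a^{(\nu)}(tN^2\tau)$ with $t\mid N^2$ and $a\in N^{-2}\Z\cap[0,1)$. After rescaling $\tau$, it suffices to realize each $\Theta_a^{(\nu)}(\tau)$ as a shadow.

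For this we use the Appell--Lerch sum
$$
A(u,v):=\frac{i\,\e((u+v)/2)\,q^{-1/8}}{(q,\e(v),q\e(-v);q)_\infty}\sum_{n\in\Z}\frac{(-1)^nq^{n(n+1)/2}\e(nv)}{1-\e(u)q^n}.
$$
Put $b=a-\frac12$ and $Z(w):=q^{-b^2/2}\e(-bw)A(b\tau+\frac56+w,\frac13)$. By \cite[Theorem 1.11]{Zw}, adding
$$
\frac12\sum_{n\in a+\Z}\Big(\operatorname{sgn}(n-b)-\operatorname{erf}\Big(\sqrt{2\pi\im\tau}\Big(n+\frac{\im w}{\im\tau}\Big)\Big)\Big)q^{-n^2/2}\e(-nw)
$$
to $Z(w)$ gives a function with the modular transformation law of a Jacobi form of weight $\frac12$ and index $-\frac12$, on an explicit congruence subgroup. Its value and its first $w$-derivative at $w=0$ therefore transform with weights $\frac12$ and $\frac32$. Integrating \eqref{Rg} term by term shows that, at $w=0$, the added sum equals $\frac1{2i}R_{g}(\tau,\overline\tau)$ with $g=\Theta_a^{(1)}$, provided that $a\ne0$. Its $w$-derivative equals $\frac12R_{g}(\tau,\overline\tau)$ with $g=\Theta_a^{(0)}$. Since $\Theta_0^{(1)}=0$, the series $Z(0)$ for $a\neq0$ and $Z'(0)/2\pi i$ supply the required shadows. Both are $q$-hypergeometric. The same theorem of Zwegers expresses their transforms under $\SL_2(\Z)$ by Appell--Lerch sums at other explicit torsion points, and this bounds the poles.
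\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{reduce} and Theorem \ref{main3}, we can test whether a $q$-hypergeometric series is zero and, if it is not, find its leading term. So assume that $f\ne0$. Compute $N$ as in Lemma \ref{shadows} and the list of Lemma \ref{list}. Let $N'$ be a multiple of $N$ which is a level for the whole list.

Suppose that $\varphi=q^\alpha f\in\X$. By Lemma \ref{shadows}, $\varphi$ has a reduced expression with all $\mu_j$ taken from the list. The weights $k$ and the orders $n_j$ are bounded by Theorem \ref{main2} and \eqref{nbound}. The $\varphi_k$ and $U_j$ have level $N'$ and the $h_{k,j}$ are unique, so the $h_{k,j}$ have level $N'$ as well. Lemma \ref{poles} bounds the poles of the modular coefficients of $h_{k,j}$ for $j\ge1$. It also does so for $j=0$, once we subtract from $\psi^\gamma_{k,a,0}$ the terms containing the $\mu_j^\gamma$, whose poles are now bounded. As before, this bounds the weights of the modular coefficients from below, and hence the degrees in $E_2$.

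We can therefore compute a multiple $B$ of $N'$ such that all $n_j\le B$ and every $h_j$ lies in the sum of the spaces
$$
E_2^{\,a}\,\eta^{-b}M_{w+b/2}(\Gamma(B)),\qquad0\le a\le B,\quad w\in\tfrac12\Z,\quad|w|\le B .
$$
Here $M_k(\Gamma(B))$ is the space of holomorphic modular forms, and $b\in\{24B,24B+1\}$ is chosen so that $w+b/2\in\Z$. Khuri-Makdisi \cite{KM} proved that for $B\ge3$ and $k\ge2$ the space $M_k(\Gamma(B))$ is spanned by products of $k$ Eisenstein series of weight $1$ on $\Gamma(B)$. These Eisenstein series and $E_2$ are $q$-hypergeometric. So $\varphi$ lies in an explicit subspace of $\X$ spanned by finitely many $q$-hypergeometric series.

The other four classes are treated in the same way. Since the symbol is well defined, $\varphi$ is a quasimock theta function exactly when the $h_j$ with $j\ge1$ are constant, and it is quasimodular exactly when they vanish. For mock theta functions and modular forms we restrict further to a single weight, to $a=0$ and to $n_j=0$. Thus for each class we obtain finitely many explicit spaces, each contained in the class, such that $q^\alpha f$ belongs to the class only if it lies in one of them.

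It remains to test such a space. Gaussian elimination on its spanning set, with the zero test above, gives a basis of $q$-hypergeometric series whose orders are distinct. The order of any non-zero element of the space is one of these orders, which leaves finitely many values of $\alpha$. For each of them we subtract basis elements from $q^\alpha f$ to cancel its leading term for as long as this is possible. Each basis element is used at most once. The series $q^\alpha f$ lies in the space if and only if the remainder is zero, and in that case we have found the required formula.
\end{proof}

\begin{remark}
We have not tried to make the constants small, and the algorithm is not practical as it stands. It treats one series at a time, so it does not classify the modular members of a family with free parameters. The argument also does not cover shadows other than unary theta series, or products of several mock theta functions.
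\end{remark}

\end{document}
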